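# Residual diffusivity for smooth incompressible flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there are smooth, deterministic, periodic, incompressible flows whose effective diffusivity converges to a finite positive definite matrix as the molecular diffusivity vanishes. One example is time-periodic and planar. Another is steady, three-dimensional and exponentially mixing. In both, the limit is the diffusivity of the noiseless flow. We also prove two-sided bounds for every smooth exponentially mixing flow.

## 1. Introduction

Let $u$ be a $C^\infty$ divergence-free vector field on $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, steady or 1-periodic in time. Throughout, $u$ has zero spatial mean. For $\kappa\ge0$ consider
$$dX_t=u(t,X_t)\,dt+\sqrt{2\kappa}\,dW_t\quad\text{in }\mathbb R^d,$$
with $X_0$ uniform on the unit cube. The effective diffusivity is the symmetric matrix defined by
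$$e\cdot D_\kappa e=\lim_{t\to\infty}\frac{\mathbb E\,|e\cdot(X_t-X_0)|^2}{2t}.\tag{1}$$
The limit exists for $\kappa>0$, but need not exist for $\kappa=0$.

For chaotic flows, $D_\kappa$ has long been conjectured to stay of order one as $\kappa\to0$. This is called *residual diffusivity*, and it is seen numerically [4, 16]. Iyer and Nolen [13] note that a rigorous proof "in even one example is still open"; see also [7].

### Previous results

- The small-$\kappa$ behaviour is known for shear flows and flows with ballistic regions, where it is $\kappa^{-1}$ [16, 17], and for steady cellular flows, where it is $\kappa^{1/2}$ [10, 15].
- Iyer and Nolen [13] replaced the flow by a noisy expanding Bernoulli map. They proved a positive lower bound and a logarithmic upper bound. Cooperman, Iyer and Nolen [7] proved convergence for such maps, and conjectured that the limits $t\to\infty$ and $\kappa\to0$ commute for general mixing maps. Their maps are not invertible, so they do not come from flows.
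- For smooth exponentially mixing flows, the dissipation-time estimates of [8, 12] give $|D_\kappa|\le C\log^2(1/\kappa)$. They give no lower bound.
- Dyatlov and Zworski [9] analysed the small-noise limit of Anosov flows. However, $\mathbb T^3$ carries no Anosov flow, and no Anosov map of $\mathbb T^2$ is isotopic to the identity.
- Armstrong and Vicol [1] obtained anomalous diffusion for Hölder fields, by a mechanism that requires roughness.

### New results

**Theorem 1.** In each of the following cases $D_0$ exists, is positive definite, and
$$\lim_{\kappa\to0}D_\kappa=D_0 .$$

(a) $u$ is the $C^\infty$ time-periodic field on $\mathbb T^2$ constructed in §5.1.

(b) $u$ is the $C^\infty$ steady exponentially mixing field on $\mathbb T^3$ of Jiang and Zhang [14], recalled in §5.2.

To my knowledge these are the first proofs of residual diffusivity for smooth deterministic periodic flows. Part (b) takes the flow itself from the preprint [14]. Nothing else in this paper depends on [14].

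Call $u$ *exponentially mixing* if its flow map $Y$ from any time $t_0$ to $t_0+t$ satisfies
$$\Big|\int\psi_1\,(\psi_2\circ Y)\Big|\le Ce^{-\gamma t}\|\psi_1\|_{C^1}\|\psi_2\|_{C^1}$$
for all mean-zero $\psi_1,\psi_2$ and all $t\ge0$.

**Theorem 2.** Let $u$ be exponentially mixing, in any dimension. Then $D_0$ exists. Fix $e\ne0$ and put $d_\kappa=e\cdot D_\kappa e$. If $d_0=0$, then $d_\kappa\to0$. If $d_0>0$, then for $0<\kappa\le\frac12$,
$$d_\kappa+\frac1{d_\kappa}\le C\log\frac1\kappa,\qquad \frac1{\log(1/\kappa)}\int_\kappa^{1/2}\Big(d_{\kappa'}+\frac1{d_{\kappa'}}\Big)\frac{d\kappa'}{\kappa'}\le C.$$

So when $d_0>0$, the conjectured order-one behaviour holds outside a set of $\kappa$ of arbitrarily small logarithmic density. We do not prove convergence in this generality, nor do we treat the particular cellular flow simulated in [4].

### Method

We use a discrete cell problem, as do Wang, Xin and Zhang [19]. To analyse a numerical scheme at fixed $\kappa>0$, they stack the time slices of one period and sum the iterates of the evolution to solve a discrete cell problem. They then compare cell problems instead of trajectories, which avoids all Gronwall factors.

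We sum a similar series for the cell problem at $\kappa=0$. The series now converges only as a distribution, and hyperbolicity replaces noise as the reason it converges. Comparing the two cell problems expresses $D_\kappa-D_0$ as a flux at frequency $\kappa^{-1/2}$. This flux tends to zero because the inviscid corrector and the adjoint viscous corrector occupy disjoint parts of phase space. The picture of escape to infinite frequency comes from the microlocal theory of Anosov flows [9]. Here escape is needed only almost everywhere.

## 2. Comparing the two cell problems

### Notation

Put $M=\mathbb T^d$ and $A=u\cdot\nabla$ in the steady case. Put $M=\mathbb T\times\mathbb T^d$ and $A=\partial_t+u\cdot\nabla$ in the time-periodic case. Let $\Phi_t$ be the flow of $A$ on $M$, and let $dz$ be Lebesgue measure. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the pairing and norm of $L^2(M)$.

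The operators $\nabla$, $\Delta$ and $D=-i\nabla$ act in $x$ only. Frequencies $k$ lie in $2\pi\mathbb Z^d$. In the time-periodic case, $H^s$ means $L^2_tH^s_x$ and $|\hat\chi(k)|$ means the $L^2_t$ norm. Constants $C,\gamma>0$ may change from line to line.

Fix $e$, and set
$$v=e\cdot u,\qquad h=\sqrt\kappa,\qquad S_T=\int_0^Tv\circ\Phi_t\,dt.$$
For $\kappa=0$, the quotient in (1) is $\|S_t\|^2/2t$. For $\kappa>0$, homogenization theory [2, 16] gives
$$e\cdot D_\kappa e=\kappa|e|^2+E_\kappa,\qquad E_\kappa=\langle v,\chi_\kappa\rangle,\qquad (A+\kappa\Delta)\chi_\kappa=-v.$$

Let $w=w_\kappa$ be the smooth solution, with zero spatial mean, of the adjoint problem
$$Aw=\kappa\Delta w+v.\tag{2}$$
Pairing (2) with $\chi_\kappa$ and with $w$ gives
$$E_\kappa=\langle v,w\rangle=\kappa\|\nabla w\|^2.$$
In particular, $\|w\|_{H^1}\le C/\kappa$.

An *inviscid corrector* is a real $\chi\in H^{-1}$ with $A\chi=-v$. Given one, define
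$$E_0=\langle v,\chi\rangle,\qquad N(\ell)^2=\sum_{|k|\le8/\ell}\ell^2|k|^2|\hat\chi(k)|^2 .$$

### The flux identity

Choose smooth radial cutoffs $p$ and $m_0$ with values in $[0,1]$. Let $p=1$ on $|\xi|\le1$ and $p=0$ on $|\xi|\ge2$. Let $m_0=1$ on $\frac12\le|\xi|\le4$, with support in $\frac14\le|\xi|\le8$. Put
$$P_\ell=p(\ell D),\qquad Q_\ell=m_0(\ell D),\qquad R_\ell=[u\cdot\nabla,P_\ell].$$

**Lemma 3.** The operators $R_\ell$, $0<\ell\le1$, are uniformly bounded on $L^2$. For fixed $K\ge1$ and $\ell=Kh\le1$,
$$\big|E_\kappa-E_0-\langle R_\ell Q_\ell\chi,Q_\ell w\rangle\big|\le K^{-1}N(\ell)\sqrt{E_\kappa}+O_K(h).\tag{3}$$
Consequently,
$$|E_\kappa-E_0|\le CN(h)\sqrt{E_\kappa}+Ch.\tag{4}$$

*Proof.* The Fourier matrix of $R_\ell$ is
$$i\,\hat u(k-k')\cdot k'\,\big(p(\ell k')-p(\ell k)\big).$$
An entry vanishes unless $\min(|k|,|k'|)\le2/\ell$ and $\max(|k|,|k'|)\ge1/\ell$. Each entry is therefore at most
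$$C|\hat u(k-k')|\,|k-k'|\,(1+|k-k'|).$$
Schur's test gives the uniform bound.

At a nonzero entry of $R_\ell-Q_\ell R_\ell Q_\ell$, one of $\ell|k|,\ell|k'|$ lies outside $[\frac12,4]$. This forces $|k-k'|\ge1/(2\ell)$ and $|k'|\le5|k-k'|$. Since $u$ is smooth, this difference is $O(\ell^\infty)$ as an operator from $H^{-1}$ to $L^2$.

Now pair the identity $AP_\ell\chi=-P_\ell v+R_\ell\chi$ with $w$ and use (2):
$$\langle P_\ell v,w-\chi\rangle=\langle R_\ell\chi,w\rangle-\kappa\langle\nabla P_\ell\chi,\nabla w\rangle .$$
The left side is $E_\kappa-E_0+O(h^\infty)$. The last term has modulus at most $(h/\ell)N(\ell)\sqrt{E_\kappa}$. This proves (3).

Finally, $\|Q_\ell\chi\|\le4N(\ell)$ and $\|Q_\ell w\|\le4K\sqrt{E_\kappa}$. Taking $K=1$ gives (4). ∎

### A convergence criterion

Let $\mathcal P=M\times(\mathbb R^d\setminus0)$. Let $\Psi_t$ be the lift of $\Phi_t$ to spatial covectors. Its generator is
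$$\mathcal X=A-\sum_j(\partial_{x_j}u\cdot\xi)\,\partial_{\xi_j}.$$
Say that $(z,\xi)$ *escapes* if the length of the covector $\Psi_{-t}(z,\xi)$ tends to infinity as $t\to+\infty$.

**Proposition 4.** Suppose an inviscid corrector $\chi$ has the following two properties.

**(B)** For every $m\in C_c^\infty(\mathbb R^d\setminus0)$, $\ \sup_{0<h\le1}\|m(hD)\chi\|_{L^4}<\infty$.

**(O)** Almost every point of $M$ has a neighbourhood $U$ on which one of the following holds:

1. $\chi\in L^2(U)$.
2. There are smooth spatial vector fields $Y_1,\dots,Y_j$ with $Y_i\chi\in L^2(U)$ such that, for a.e. $z\in U$, every $\xi\ne0$ annihilating all the $Y_i(z)$ escapes.

Then $E_\kappa\to E_0$ as $\kappa\to0$.

Condition (B) is an $L^4$ form of the upper bound in Batchelor's law.

*Proof.* Summing (B) over dyadic shells gives $\sup_{\ell\le1}N(\ell)<\infty$. By (4), $E_\kappa$ is bounded. By (3), it suffices to show that for each fixed $K$,
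$$\langle R_\ell Q_\ell\chi,Q_\ell w\rangle\to0\qquad(\ell=Kh,\ h\to0),\tag{5}$$
and then to let $K\to\infty$.

*Step 1: defect measures.* We use the standard semiclassical calculus [20, Chapters 4 and 5], with $t$ as a parameter. For $\sigma\in C_c^\infty(\mathcal P)$, write $\mathrm{Op}(\sigma)=\sigma(z,hD)$. Up to $O(h^\infty)$ between any two Sobolev spaces, this operator is unchanged by inserting on either side a cutoff $m(hD)$ with $m=1$ near the frequency support of $\sigma$.

For every $m\in C_c^\infty(\mathbb R^d\setminus0)$, both $m(hD)w$ and $m(hD)\chi$ are bounded in $L^2$. Hence every sequence $h\to0$ has a subsequence along which there are nonnegative Radon measures $\mu,\nu$ on $\mathcal P$ with
$$\langle \mathrm{Op}(\sigma)w,w\rangle\to\int\sigma\,d\mu,\qquad \langle \mathrm{Op}(\sigma)\chi,\chi\rangle\to\int\sigma\,d\nu .$$
Moreover, $\|\mathrm{Op}(\sigma)w\|^2$ and $\|\mathrm{Op}(\sigma)^*w\|^2$ tend to $\int|\sigma|^2d\mu$, and likewise for $\chi$ and $\nu$. It is enough to prove (5) along such a subsequence. Let $\mathcal E\subset\mathcal P$ be the Borel set of escaping points.

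*Step 2: $\mu(\mathcal E)=0$.* Since $\|h\nabla w\|^2=E_\kappa$, we have $\int|\xi|^2d\mu\le C$. Antisymmetry of $A$ gives
$$\langle[A,\mathrm{Op}(\sigma)]w,w\rangle=-\langle \mathrm{Op}(\sigma)w,Aw\rangle-\langle \mathrm{Op}(\sigma)Aw,w\rangle .$$
Insert $Aw=h^2\Delta w+v$. The terms containing the smooth function $v$ are $O(h^\infty)$. In the limit,
$$\int\mathcal X\sigma\,d\mu=2\int|\xi|^2\sigma\,d\mu .$$

Apply this to $\sigma\circ\Psi_t$ with $\sigma\ge0$. It shows that $\int\sigma\circ\Psi_t\,d\mu$ is nondecreasing in $t$. Thus $\mu(\mathcal B)\le\mu(\Psi_{-t}\mathcal B)$ for all Borel sets $\mathcal B$ and all $t\ge0$.

Let $\mathcal B_{T,L}$ be the set of points whose backward covector has length at least $L$ at all times $t\ge T$. Then
$$\mu(\mathcal B_{T,L})\le\mu\{|\xi|\ge L\}\le CL^{-2}.$$
These sets increase with $T$, and their union contains $\mathcal E$. Letting $T\to\infty$ and then $L\to\infty$ gives $\mu(\mathcal E)=0$.

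*Step 3: $\nu(\mathcal P\setminus\mathcal E)=0$.* By (B) and Hölder's inequality,
$$\int\psi(z)|m(\xi)|^2\,d\nu\le C_m\|\psi\|$$
for all smooth $\psi\ge0$. So $\nu$ has no mass above any Lebesgue null set of $M$.

Let $\sigma$ be supported above a neighbourhood $U$ from (O). In case 1, $\mathrm{Op}(\sigma)\chi\to0$, because a fixed $L^2$ function has vanishing mass at high frequencies. So $\nu=0$ above $U$. In case 2,
$$\mathrm{Op}(i\sigma\,\xi\cdot Y_i)\chi=h\,\mathrm{Op}(\sigma)Y_i\chi+O(h)=O(h)\quad\text{in }L^2.$$
So above $U$, the measure $\nu$ is carried by the covectors annihilating all the $Y_i$. Countably many such $U$ cover $M$ up to a null set, and the claim follows.

*Step 4: conclusion.* We have $R_{Kh}=\mathrm{Op}(c)+O(h)$ on $L^2$, where $c=\mathcal X(p(K\xi))\in C_c^\infty(\mathcal P)$. By Steps 2 and 3, $\mu$ and $\nu$ are mutually singular. Given $\delta>0$, we can therefore split $c=c_1+c_2$ smoothly, with
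$$\int|c_1|^2d\nu+\int|c_2|^2d\mu\le\delta^2.$$
The modulus of the pairing in (5) is at most
$$\|\mathrm{Op}(c_1)Q_\ell\chi\|\,\|Q_\ell w\|+\|Q_\ell\chi\|\,\|\mathrm{Op}(c_2)^*Q_\ell w\|+o(1)\le C_K\delta+o(1).$$
This proves (5). ∎

## 3. Proof of Theorem 2

The function $v\circ\Phi_t$ is bounded in $L^2$, and its $k$-th Fourier coefficient is at most $C|k|e^{-\gamma t}$. Splitting into low and high frequencies gives $\|v\circ\Phi_t\|_{H^{-1}}\le Ce^{-\gamma t}$, with a smaller $\gamma$.

Hence $\chi=\lim_{T\to\infty}S_T$ is an inviscid corrector, and
$$\|\chi-S_T\|_{H^{-1}}\le Ce^{-\gamma T},\qquad \|S_T\|^2=2\int_0^T(T-t)\langle v,v\circ\Phi_t\rangle\,dt=2TE_0+O(1).\tag{6}$$
So $D_0$ exists and $d_0=E_0$.

If $E_0=0$, then $S_T$ is bounded in $L^2$, so $\chi\in L^2$. Dominated convergence gives $N(h)\to0$, and (4) gives $E_\kappa\to0$.

Now let $E_0>0$. Taking $T=\gamma^{-1}\log L$ in (6) gives
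$$\sum_{|k|\le L}|\hat\chi(k)|^2\le C\log L\qquad(L\ge2).$$
This bounds $N(h)$ directly. By Fubini's theorem it also bounds the logarithmic integral of $N^2$:
$$N(h)^2+\int_h^1N(\ell)^2\frac{d\ell}\ell\le C\sum_{|k|\le8/h}|\hat\chi(k)|^2\le C\log\frac8h.\tag{7}$$

By (4), $E_\kappa\le C(1+N(h)^2)$. For small $h$, (4) also shows that either $E_\kappa\ge E_0/2$ or $CN(h)\sqrt{E_\kappa}\ge E_0/4$. Therefore
$$d_\kappa+d_\kappa^{-1}\le C\big(1+N(h)^2\big)$$
for small $\kappa$. For the remaining $\kappa$, use $\kappa|e|^2\le d_\kappa\le C/\kappa$. Both claims now follow from (7). ∎

## 4. Flows with a pseudo-Anosov model

### 4.1 Statement

A *flat surface* is a closed connected oriented surface $S$ with a finite nonempty set $V$ and an atlas on $S^\circ=S\setminus V$ whose transition maps are $q\mapsto\pm q+c$. The points of $V$ are cone points whose angles are multiples of $\pi$. Put $r(q)=\operatorname{dist}(q,V)$. Note that $1/r\in L^1(S)$.

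A *linear pseudo-Anosov map* is a homeomorphism $f$ of $S$ that fixes $V$ and has derivative $\pm\operatorname{diag}(\lambda,\lambda^{-1})$ in these charts, where $\lambda>1$. Write $\partial_+$ and $\partial_-$ for the unit unstable and stable vector fields. They are defined up to sign, which never matters below.

We use the following classical facts ([11, Exposés 9–11]; see [5, §6.1] for cone angle $\pi$). The map $f$ is mixing for area. It has a finite Markov partition into flat rectangles, and the transition matrix is primitive.

Now let $\dim M=3$, so that $u$ is steady on $\mathbb T^3$ or time-periodic on $\mathbb T^2$.

**Theorem 5.** Suppose there are an open invariant set $\Omega\subset M$ with null boundary, a smooth function $a>0$ on $M$, a linear pseudo-Anosov map $f$, and a diffeomorphism
$$\Pi:\ (S^\circ\times\mathbb R)\big/\big((q,s+1)\sim(fq,s)\big)\longrightarrow\Omega$$
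with the following properties.

- **(H1)** $\Pi$ carries $\partial_s$ to $Z:=a^{-1}A$, and carries $dq\,ds$ to a constant multiple of $a\,dz$. In the time-periodic case, $a=1$ and $t\circ\Pi=s$.
- **(H2)** $\|D\Pi\|+\|(D\Pi)^{-1}\|\le C/r(q)$ for $0\le s\le1$.
- **(H3)** Trajectories outside $\Omega$, lifted to $\mathbb R^d$, stay within a fixed distance of their starting points.
- **(H4)** For every $e\ne0$, the form $e\cdot dx$ is not exact on $\Omega$.

Then $D_0$ exists, is positive definite, and $D_\kappa\to D_0$.

We use $(q,s)$ as coordinates on $\Omega$. By (H1), $\partial_\pm$ are spatial vectors. By (H2),
$$|\Pi_*\partial_\pm(q,s)|\le \frac{C\lambda^{\pm k}}{r(f^kq)}\qquad(k\le s\le k+1,\ k\in\mathbb Z).\tag{8}$$
We shall also use the weight
$$J(q)=\sum_{k\ge0}\frac{\lambda^{-k}}{r(f^{-k}q)}.$$
It belongs to $L^1(S)$, so it is finite almost everywhere.

### 4.2 Frequency localization

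Discard the finitely many unstable leaves that meet $V$ or contain a side of a Markov rectangle. They form an invariant null set.

**Lemma 6.** Let $\psi$ be Lipschitz on $S$ with mean zero. Its average over any unstable segment of length $L$ has modulus at most $CL^{-\gamma}\|\psi\|_{\rm Lip}$.

*Proof.* Call an unstable segment that traverses the $i$-th rectangle a *crossing of type $i$*. If $I$ is a crossing, then $f^nI$ is a union of crossings, counted by the $n$-th power of the transition matrix.

The lengths and the widths of the rectangles are the right and left Perron eigenvectors of this matrix. So the fraction of the length of $f^nI$ that has type $j$ converges exponentially fast to the relative area of the $j$-th rectangle.

Stable segments contract by $\lambda^{-n}$. Hence the average of $\psi\circ f^n$ over a crossing of type $j$ differs from its average over the $j$-th rectangle by at most $C\lambda^{-n}\|\psi\|_{\rm Lip}$. Together these facts show that the average of $\psi$ over $f^{2n}I$ is $O(\lambda^{-\gamma n}\|\psi\|_{\rm Lip})$.

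Given a segment of length $L\ge1$, choose $n$ with $\lambda^{2n}\asymp\sqrt L$. Its image under $f^{-2n}$ has length comparable to $\sqrt L$. That image is a union of crossings and two end pieces of bounded length. The claim follows, and it is trivial for $L\le1$. ∎

Call a function $H$ on $S^\circ\times[0,1]$ *admissible* if it is bounded and $C^1$, satisfies $|\nabla_{q,s}H|\le C/r$, and has mean zero on each slice $s=\text{const}$. Put $H_n(q,s)=H(f^nq,s)$. We regard $H_n$ as a function on $M$ that vanishes outside $\Omega$.

**Lemma 7.** Let $H$ be admissible and $n\ge0$. For smooth $\psi$ on $M$, for $m\in C_c^\infty(\mathbb R^d\setminus0)$, and for $0<h\le1$,
$$|\langle H_n,\psi\rangle|\le C\lambda^{-\gamma n}\big(\|\psi\|_\infty+\|\partial_+\psi\|_{L^1(S\times[0,1])}\big),\tag{9}$$
$$\|m(hD)H_n\|_{L^4}\le C_m\min\big(h\lambda^n,(h\lambda^n)^{-1}\big)^\gamma.\tag{10}$$

*Proof.* Let $\mathcal M_L$ be the operator that averages over the centred unstable segment of length $L$ in each slice. Sliding along leaves preserves area, so $\mathcal M_L$ is symmetric and contracts every $L^p$. Moreover,
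$$\|\psi-\mathcal M_L\psi\|_1\le L\|\partial_+\psi\|_1,\qquad \mathcal M_LH_n=(\mathcal M_{L\lambda^n}H)_n .$$

Let $\zeta_\delta(q)\in[0,1]$ be a $\delta^{-1}$-Lipschitz cutoff, equal to $0$ for $r\le\delta$ and to $1$ for $r\ge2\delta$. Then $\zeta_\delta H$ is $C\delta^{-1}$-Lipschitz, and it differs from $H$ by $O(\delta^2)$ in $L^1$ on each slice. Lemma 6 gives
$$\|\mathcal M_LH\|_1\le C(\delta^2+\delta^{-1}L^{-\gamma}).$$
Optimizing in $\delta$ gives $\|\mathcal M_LH\|_1\le CL^{-\gamma}$, with a smaller $\gamma$.

By (H1), $\langle H_n,\psi\rangle$ is a constant multiple of $\iint H_n\,(\psi/a)\,dq\,ds$. Split $\psi/a$ into $\mathcal M_L(\psi/a)$ and a remainder. This yields
$$|\langle H_n,\psi\rangle|\le C(L\lambda^n)^{-\gamma}\|\psi\|_\infty+CL\big(\|\psi\|_\infty+\|\partial_+\psi\|_1\big).\tag{11}$$
Taking $L=\lambda^{-n/2}$ proves (9).

Since $m(hD)H_n$ is uniformly bounded, it suffices to prove (10) with the $L^1$ norm. There are two cases.

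*Case $h\lambda^n\ge1$.* Take $\psi=m(hD)^*\psi'$ with $\|\psi'\|_\infty\le1$. Then $\|\psi\|_\infty\le C$. By (8) and $1/r\in L^1$,
$$\|\partial_+\psi\|_1\le C\|\nabla\psi\|_\infty\le C/h.$$
Apply (11) with $L=(h\lambda^{-n})^{1/2}$ and take the supremum over $\psi'$.

*Case $h\lambda^n\le1$.* Let $\eta_\delta(s)\in[0,1]$ be a $\delta^{-1}$-Lipschitz cutoff that vanishes within distance $\delta$ of $\{0,1\}$ and equals $1$ beyond distance $2\delta$. Consider
$$\eta_\delta(s)\,\zeta_\delta(q)\,(\zeta_\delta H)(f^nq,s).$$
This function is within $C\delta$ of $H_n$ in $L^1$. By (H2), its extension by zero is $C\delta^{-2}\lambda^n$-Lipschitz on $M$. Since $m(0)=0$,
$$\|m(hD)H_n\|_1\le C(\delta+h\lambda^n\delta^{-2}).$$
Take $\delta=(h\lambda^n)^{1/3}$. ∎

### 4.3 Proof of Theorem 5

Let $\varphi_s$ be the flow of $Z$. It preserves $a\,dz$. Put
$$F=\varphi_1,\qquad g=v/a,\qquad G=\int_0^1g\circ\varphi_s\,ds .$$
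The function $G$ is smooth on $M$. It is the displacement of $F$ in the direction $e$.

**Step 1: the discrete cell problem, and condition (B).** By (H3), the functions
$$\mathbf 1_{\Omega^c}\,\frac1T\int_0^TS_t\,dt$$
are uniformly bounded. Applying $A$ to them gives $\mathbf 1_{\Omega^c}(S_T/T-v)$. So any weak-* limit point $b$ is bounded, vanishes on $\Omega$, and satisfies $Ab=-\mathbf 1_{\Omega^c}v$. Integrating this equation gives $\int_{\Omega^c}v=0$, and hence $\int_\Omega v=0$.

Let $\bar g(s)$ be the mean of $g$ on the slice $s$. It is smooth and 1-periodic, and $\int_0^1\bar g=0$ by (H1). Therefore $G$ and $g-\bar g$ are admissible, and $\beta(s)=-\int_0^s\bar g$ is periodic. Define
$$\chi^0=\sum_{n\ge0}G_n=\sum_{n\ge0}\mathbf 1_\Omega\,G\circ F^n,\qquad \chi=\chi^0+\mathbf 1_\Omega\beta+b .$$

The series converges in $H^{-1}$. For the nonzero modes this follows from (10) with dyadic $h$. The zero mode vanishes in the time-periodic case and is controlled by (9) in the steady case. The sum solves the discrete cell problem
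$$\chi^0-\chi^0\circ F=\mathbf 1_\Omega G.\tag{12}$$

Since $\Omega$ is invariant,
$$Z\sum_{k<n}G_k=\mathbf 1_\Omega\,(g\circ F^n-g).$$
By (9) applied to $g-\bar g$, the right side converges to $\mathbf 1_\Omega(\bar g-g)$ in distributions. Hence $Z\chi=-g$, and $\chi$ is an inviscid corrector.

The right side of (10) is summable in $n$, uniformly in $h$. Since $\beta$ and $b$ are bounded, (B) holds.

**Step 2: condition (O).** Outside $\overline\Omega$ we have $\chi=b\in L^\infty$.

Locally on $\Omega$, the function $e\cdot x+\sum_{k<n}G_k$ equals $(e\cdot x)\circ F^n$ up to a constant. By (8), its $\partial_-$ derivative tends to zero in $L^1$. Therefore, on $\Omega$,
$$\partial_-(e\cdot x+\chi)=0,\qquad Z(e\cdot x+\chi)=0.\tag{13}$$
In particular, $\partial_-\chi$ and $Z\chi$ are smooth there. In (O) we use the field $\partial_-$ in the time-periodic case, and the two fields $\partial_-,Z$ in the steady case.

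Let $z=(q,s)$ with $0\le s\le1$ and $J(q)<\infty$. Let $\xi\ne0$ be a spatial covector annihilating the chosen fields. Then $\xi(\partial_+)\neq0$. We have
$$\Phi_{-t}(q,s)=(q,s_t),\qquad\text{where}\quad\int_{s_t}^sa^{-1}(q,s')\,ds'=t.\tag{14}$$

Thus $D\Phi_{-t}\partial_+=\partial_++(\partial_+s_t)Z$. In the time-periodic case $\partial_+s_t=0$. In the steady case the transported covector $\xi_{-t}$ annihilates $Z$. In both cases,
$$\xi_{-t}\big(\Pi_*\partial_+(q,s_t)\big)=\xi(\partial_+)\neq0 .$$
As $t\to\infty$ we have $s_t\to-\infty$. So the vector on the left tends to zero, by (8) and $J(q)<\infty$. Hence $|\xi_{-t}|\to\infty$, and (O) holds.

Proposition 4 now gives $e\cdot D_\kappa e\to E_0$.

**Step 3: the limit is the noiseless diffusivity.** Since $S_t=\chi-\chi\circ\Phi_t$,
$$\frac{\|S_T\|^2}{2T}=\frac1T\int_0^T\langle v,S_t\rangle\,dt=E_0-\langle v_T,\chi\rangle,\qquad v_T=\frac1T\int_0^Tv\circ\Phi_{-t}\,dt .$$

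The functions $v_T$ are uniformly bounded, and they tend to zero in $L^2$. On $\Omega$ this follows from ergodicity of the suspension flow and from $\int_\Omega v=0$. Outside $\Omega$ it follows from (H3).

Differentiating (14) and using (8) gives $|\partial_+s_t|\le CJ$. It follows that $|\partial_+(v\circ\Phi_{-t})|\le CJ$ for all $t\ge0$. By (9),
$$|\langle v_T,G_n\rangle|\le C\lambda^{-\gamma n}$$
uniformly in $T$. Dominated convergence for the series gives $\langle v_T,\chi\rangle\to0$.

So $D_0$ exists and $e\cdot D_0e=E_0$. Since $e$ is arbitrary, $D_\kappa\to D_0$.

**Step 4: positivity.** The argument of Step 3 applies equally to $(\varphi_s,\,g,\,a\,dz)$, with the same corrector $\chi$ and with $s_t=s-t$. Together with (H3), it gives
$$E_0=\lim_{n\to\infty}\frac1{2n}\int\Big|\sum_{k<n}G_k\Big|^2a\,dz .$$
The correlations $\int G_k\,G\,a\,dz$ decay exponentially by (9). Hence the integral above equals $2nE_0+O(1)$.

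Suppose $E_0=0$. Then the partial sums are bounded in $L^2$, so $\chi^0\in L^2(\Omega)$. By (12), locally on $\Omega$ and up to a constant,
$$e\cdot x+\chi^0=(e\cdot x)\circ F^{-n}+\chi^0\circ F^{-n}.$$
By (8), the $\partial_+$ derivative of the first term on the right tends to zero in $L^1$. Since $f$ is mixing, the second term converges weakly to a function of $s$ alone. Therefore $\partial_+(e\cdot x+\chi)=0$.

Together with (13), this says that $d\chi=-e\cdot dx$ on $\Omega$. By (H4), $e=0$. So $D_0$ is positive definite. ∎

## 5. Proof of Theorem 1

### 5.1 A time-periodic flow on $\mathbb T^2$

We use Thurston's two-twist construction [18], followed by an area-preserving blow-up as in Berger and Turaev [3]. Informally, the flow alternates between two overlapping lattices of counter-rotating vortices.

**The pseudo-Anosov map.** In $\mathbb T^2$, let $c_1$ and $c_2$ be the circles of radius $2/5$ centred at $(0,0)$ and $(\frac12,\frac12)$. They are embedded and contractible. They cross in eight points, and all complementary regions are discs.

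The dual cell decomposition has one quadrilateral around each crossing. Make each quadrilateral an oriented unit square, with $c_1$ as its horizontal midline and $c_2$ as its vertical midline. This gives a flat surface $S$ homeomorphic to $\mathbb T^2$. Let $V$ be its set of vertices.

The complement of the horizontal edges is an open cylinder of circumference 8 and height 1, with core $c_1$. Define $T_1(x,y)=(x+8y,y)$ on this cylinder, and let $T_1$ be the identity on the horizontal edges. Likewise define $T_2(x,y)=(x,y+8x)$ on the cylinder with core $c_2$, and let $T_2$ be the identity on the vertical edges.

Both maps are affine and fix $V$ pointwise. The map $f=T_1T_2$ has derivative
$$\pm\begin{pmatrix}65&8\\8&1\end{pmatrix}.$$
This matrix is symmetric, with eigenvalues $\lambda>1$ and $\lambda^{-1}$. After a rotation of the charts, $f$ is a linear pseudo-Anosov map.

Consider a vertex with cone angle $j\pi$. Near it, $T_1$ fixes the horizontal rays and $T_2$ fixes the vertical rays. Both therefore map each sector of the form $\{xy\ge0\}$ into itself. Hence $f$ preserves each unstable ray.

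Use polar coordinates $(r,\vartheta)$ at the vertex, with $\vartheta\in\mathbb R/j\pi\mathbb Z$ measured from an unstable ray. Put $\rho=r^2/2$. The area form is $d\rho\wedge d\vartheta$. Near the vertex, $f$ is the time-one map of
$$\dot\rho=2(\log\lambda)\,\rho\cos2\vartheta,\qquad\dot\vartheta=-(\log\lambda)\sin2\vartheta .$$
This is the Hamiltonian flow of $(\log\lambda)\rho\sin2\vartheta$.

**Smoothing.** Replace each vertex by a closed disc. To do this, extend the coordinate $\rho$ to $[-1,0]$ and collapse $\rho=-1$ to the centre of the disc. There we use polar radius $\sqrt{1+\rho}$ and polar angle $2\vartheta/j$. The result is a smooth torus with a smooth area form.

On each disc, extend $f$ by the time-one map of the Hamiltonian
$$(\log\lambda)\,\eta(\rho)\,\rho\sin2\vartheta,$$
where $\eta$ is smooth, $\eta=1$ for $\rho\ge-\frac14$, and $\eta=0$ for $\rho\le-\frac12$. This flow preserves the circle $\rho=0$, and its time-one map agrees with $f$ for small $\rho>0$. We obtain a $C^\infty$ area-preserving diffeomorphism $\hat f$.

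Normalize the total area to one. By Moser's theorem we may identify the new torus with $\mathbb T^2$ and its area with Lebesgue measure. Then $S^\circ$ is the complement of finitely many disjoint closed invariant discs.

**The lift.** Since $c_i$ is contractible, its cylinder lifts to disjoint bounded copies in the universal cover of $S$. Lift $T_i$ by twisting each copy and fixing the remaining edges. These lifts commute with the deck transformations and fix every lifted vertex. Their composition determines a lift $\tilde f:\mathbb R^2\to\mathbb R^2$ of $\hat f$. It commutes with $\mathbb Z^2$ and preserves every lifted disc.

We claim that
$$\int_{\mathbb T^2}(\tilde f(x)-x)\,dx=0.\tag{15}$$
An area-preserving bijection of a bounded set has zero mean displacement. This applies to $\tilde f$ on each lifted disc. It also applies to the lift of $T_i$ on a lifted cylinder, which is a fundamental domain for $S^\circ$ up to a null set. Mean displacement is additive under composition, so (15) follows.

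**The velocity field.** An area-preserving diffeomorphism of $\mathbb T^2$ that acts trivially on homology is smoothly isotopic to the identity through area-preserving diffeomorphisms; see [6]. Choose such an isotopy from the identity to $\hat f$, constant near its endpoints. Lift it to $\mathbb R^2$, and subtract its mean displacement at each time. By (15), the resulting isotopy $\tilde f_t$ ends at $\tilde f$.

Its generator $u$ is divergence-free, has zero spatial mean, and vanishes near $t=0$ and $t=1$. It therefore extends to a $C^\infty$ time-periodic field. Let $\hat f_t$ be its flow on $\mathbb T^2$.

**The hypotheses of Theorem 5.** Put $a=1$ and $\Pi(q,s)=(s,\hat f_s(q))$, and let $\Omega$ be the image of $\Pi$. Its boundary is a finite union of smooth surfaces.

- (H1) holds by construction.
- (H2) holds because the map $(r,\vartheta)\mapsto(r^2/2,\vartheta)$, from the cone metric to $d\rho^2+d\vartheta^2$, has singular values $r$ and $1/r$.
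- (H3) holds because $\tilde f$ preserves each lifted disc.
- (H4) holds because removing disjoint discs from $\mathbb T^2$ leaves loops in every homology class.

This proves Theorem 1(a). ∎

### 5.2 A steady exponentially mixing flow on $\mathbb T^3$

**The flow of Jiang and Zhang** [14, Theorem 1.1 and §§2–5]. Let
$$S=\mathbb R^2/(2\mathbb Z)^2,\qquad V=\mathbb Z^2/(2\mathbb Z)^2,\qquad f=\begin{pmatrix}13&8\\8&5\end{pmatrix}.$$
They suspend $f$ under an explicit smooth $\mathbb Z^2$-periodic roof function $\tau\ge1$, equal to 1 near $V$.

Near each of the four closed orbits over $V$, they use coordinates $s\in\mathbb R/\mathbb Z$ and
$$\varrho e^{i\vartheta}=\lambda^sq_++i\lambda^{-s}q_-,$$
where $q_\pm$ are the eigencoordinates of $f$. They remove the orbit and fill in a new circle, by declaring
$$(\varrho\cos2\pi s,\ \varrho\sin2\pi s,\ -\vartheta)\tag{16}$$
to be smooth coordinates. They prove three facts:

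- The vector field and its invariant volume form extend smoothly to the resulting closed manifold $\mathcal N$.
- $\mathcal N$ is diffeomorphic to $\mathbb T^3$.
- The flow is exponentially mixing for Hölder observables.

The field $u$ is the image of this field under a diffeomorphism $\mathcal N\to\mathbb T^3$ that carries the normalized volume to Lebesgue measure.

**The field has mean zero.** Since $f\equiv I\pmod2$, the group $\Gamma=\mathbb Z^2/(2\mathbb Z)^2$ acts freely on $\mathcal N$ by translations in $q$. It preserves the field and the volume.

The quotient $\mathcal N/\Gamma$ is obtained from the once-punctured torus bundle with monodromy $f$, by a filling that kills a loop running once around the base. Hence
$$H_1(\mathcal N/\Gamma;\mathbb Z)=\mathbb Z^2/(f-I)\mathbb Z^2.$$
This group is finite, because $\det(f-I)=-16$.

So the $\Gamma$-average of any closed 1-form $\omega$ on $\mathcal N$ is exact. Averaging does not change $\int\omega(u)\,dz$, so this integral vanishes. Taking $\omega=dx_i$ gives $\int u=0$.

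**The hypotheses of Theorem 5.** Let $\Omega$ be the complement of the four new circles. Choose a smooth nondecreasing function $\theta$ on $[0,1]$, equal to 0 near 0 and to 1 near 1. For $0\le s\le1$, let $\Pi(q,s)$ be the point of the suspension above $q$ at height
$$s+(\tau(q)-1)\,\theta(s).$$

- (H1) holds with $a^{-1}=1+(\tau(q)-1)\theta'(s)$. This function equals 1 near the four circles, so it is smooth on $\mathbb T^3$.
- (H2) holds because $\varrho\asymp r(q)$, and the coordinate change (16) and its inverse have derivatives of size $O(1/\varrho)$.
- (H3) holds because the motion on each new circle is $\dot\vartheta=-(\log\lambda)\sin2\vartheta$. Each trajectory there stays in an arc between two equilibria.
- (H4) holds because every loop in $\mathbb T^3$ can be moved off four embedded circles.

This proves Theorem 1(b). ∎

## References

1. S. Armstrong, V. Vicol, Anomalous diffusion by fractal homogenization, *Ann. PDE* 11 (2025).
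2. A. Bensoussan, J.-L. Lions, G. Papanicolaou, *Asymptotic Analysis for Periodic Structures*, North-Holland, 1978.
3. P. Berger, D. Turaev, On Herman's positive entropy conjecture, *Adv. Math.* 349 (2019).
4. L. Biferale, A. Crisanti, M. Vergassola, A. Vulpiani, Eddy diffusivities in scalar transport, *Phys. Fluids* 7 (1995).
5. P. Boyland, Transitivity of surface dynamics lifted to Abelian covers, arXiv:0804.2245.
6. C. Conley, E. Zehnder, The Birkhoff–Lewis fixed point theorem and a conjecture of V. I. Arnold, *Invent. Math.* 73 (1983).
7. W. Cooperman, G. Iyer, J. Nolen, Residual diffusivity for expanding Bernoulli maps, arXiv:2505.19378.
8. M. Coti Zelati, M. Delgadino, T. Elgindi, On the relation between enhanced dissipation timescales and mixing rates, *Comm. Pure Appl. Math.* 73 (2020).
9. S. Dyatlov, M. Zworski, Stochastic stability of Pollicott–Ruelle resonances, *Nonlinearity* 28 (2015).
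10. A. Fannjiang, G. Papanicolaou, Convection enhanced diffusion for periodic flows, *SIAM J. Appl. Math.* 54 (1994).
11. A. Fathi, F. Laudenbach, V. Poénaru, *Travaux de Thurston sur les surfaces*, Astérisque 66–67, 1979.
12. Y. Feng, G. Iyer, Dissipation enhancement by mixing, *Nonlinearity* 32 (2019).
13. G. Iyer, J. Nolen, Residual diffusivity for noisy Bernoulli maps, arXiv:2409.12410.
14. N. Jiang, W. Zhang, A smooth autonomous flow with exponential mixing on the three-torus, arXiv:2610.15717.
15. L. Koralov, Random perturbations of 2-dimensional Hamiltonian flows, *Probab. Theory Related Fields* 129 (2004).
16. A. Majda, P. Kramer, Simplified models for turbulent diffusion, *Phys. Rep.* 314 (1999).
17. I. Mezić, J. Brady, S. Wiggins, Maximal effective diffusivity for time-periodic incompressible fluid flows, *SIAM J. Appl. Math.* 56 (1996).
18. W. Thurston, On the geometry and dynamics of diffeomorphisms of surfaces, *Bull. Amer. Math. Soc.* 19 (1988).
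19. Z. Wang, J. Xin, Z. Zhang, Convergence analysis of a Lagrangian numerical scheme in computing effective diffusivity of 3D time-dependent flows, arXiv:2106.00953.
20. M. Zworski, *Semiclassical Analysis*, American Mathematical Society, 2012.
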